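\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm2}{Theorem}
\newtheorem*{cor2}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\bdy}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\st}{\operatorname{st}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}
\title{Finding taut foliations of least depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the least depth of a taut foliation of any compact, orientable, irreducible $3$--manifold whose boundary is empty or a union of tori. In particular, the depth of a knot is computable. This settles the recognition part of a question of Calegari, where algorithms had been known for depths zero and one. The proof uses normal surfaces, but the surfaces it needs are not expected to be fundamental. We show that the effect of cutting along a surface depends only on its guts, on the way the guts are joined by $I$--bundles, and on the topology of the small $I$--bundles. We then show that every such pattern that occurs is realized by a normal surface of computably bounded weight. The bound comes from a shortening theorem for integer solutions of systems of interval identifications, which preserves both the connections and the separations among finitely many marked points.
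\end{abstract}

\maketitle

\section{Introduction}

In 1983 D.~Gabai \cite{Gab} constructed taut foliations of finite depth on all knot exteriors, and on all irreducible $3$--manifolds with positive first Betti number and empty or toral boundary. The least depth that can be achieved measures how far the manifold is from fibering over the circle. A construction gives an upper bound for it. A lower bound has to deal with all foliations at once.

In this paper a foliation has codimension one, is co-oriented, and is of class $C^0$. Its leaves may be taken smooth \cite{Cal2}. Let $M$ be a compact, connected, orientable $3$--manifold whose boundary is empty or a union of tori. As in \cite[Theorem 5.5]{Gab}, a foliation of $M$ is required to be transverse to $\bdy M$ and to restrict to a suspension on each boundary torus. It is {\it taut} if every leaf meets a closed transversal.

A compact leaf has {\it depth} $0$. A leaf $L$ has depth $j>0$ if $\overline L\setminus L$ consists of leaves of depth less than $j$, at least one of which has depth $j-1$. The depth of a foliation is the largest depth of a leaf, and $\depth(M)$ is the least depth of a taut foliation of $M$. We set $\depth(M)=\infty$ if there is no taut foliation of finite depth. The depth of a knot is that of its exterior.

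\vspace{.1in}\noindent{\footnotesize DEPTH PROBLEM}. {\it Given $M$ and an integer $k$, decide whether $\depth(M)\le k$.}

\vspace{.1in}
D.~Calegari \cite[Question 2.2]{Cal} asks for an algorithmic procedure to produce and to recognize hyperbolic knots of any given depth. He records that depths $0$ and $1$ can be recognized, and we know of no earlier algorithm for any larger depth. Cantwell and Conlon \cite{CC} found satellite knots of arbitrarily large depth, and Kobayashi \cite{Kob} found a hyperbolic knot of depth at least two. Depth one is well understood through foliation cones \cite{CC2} and sutured Floer homology \cite{AFJ}, and Floer homology gives upper bounds for depth \cite{Juh,Li}. Agol and Li \cite{AL} decide whether a manifold has a Reebless foliation, but their algorithm does not control depth.

We solve the Depth Problem in Section 6.

\begin{thm2}
There is an algorithm that computes $\depth(M)$ for any triangulated compact, connected, orientable, irreducible $3$--manifold $M$ whose boundary is empty or a union of tori. When the depth is finite, the algorithm also returns a sequence of surfaces from which a taut foliation of that depth is built.
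\end{thm2}

\begin{cor2}
The depth of a knot in $S^3$ can be computed from a diagram. In particular, for every $n$ one can recognize the hyperbolic knots of depth $n$, and those of depth at least $n$.
\end{cor2}

A foliation of finite depth comes from a sequence of cuts along surfaces, and at each stage there are infinitely many surfaces to try. Cutting along a normal surface leaves two kinds of pieces: the guts, for which there are finitely many possibilities, and $I$--bundles of unbounded size. This observation underlies Lackenby's work on sutured hierarchies \cite{Lac}. Agol and Zhang \cite{AZ} show, under natural hypotheses, that suitably defined guts are constant on open faces of the Thurston norm ball.

For depth, however, it is not enough to know the guts. A compact $I$--bundle imposes a relation among the holonomies around its boundary annuli. So we must know which annuli of the guts are joined by the same $I$--bundle. This is not a linear condition on normal coordinates, and it can be lost on passing to a summand. Our algorithm replaces the surface by a smaller one having the same guts, joined in the same way.

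Section 3 provides the combinatorial tool for this replacement. In Section 4 we express depth in terms of cuts along compact surfaces, and we show that the genus of an $I$--bundle does not matter once it is at least two. In Section 5 these results are combined to give a finite, constructible list of surfaces at each stage.

\section{Background Material}

Manifolds of dimension three are compact and oriented, and need not be connected. We write $I=[0,1]$. General references are \cite{CaCo,HH} for foliations and \cite{Mat} for normal surfaces.

\subsection{Foliations.}
We use the following theorems of Novikov, Rosenberg, Thurston \cite{Thu} and Goodman \cite{Goo}. For their use in class $C^0$, and for the existence of a transverse one-dimensional foliation, see \cite{Gab,HH,Sol}.

\begin{thm}\label{classical}
Suppose $N$ has a foliation with no sphere leaf, and each component of $\bdy N$ is either a leaf or a transverse torus foliated as a suspension.
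\begin{enumerate}
\item If there is no Reeb component, then $N$ is irreducible and every leaf is $\pi_1$--injective. Moreover, every finite union of closed leaves, with the co-orientation of the foliation, minimizes the Thurston norm in its homology class.
\item If no component of $\bdy N$ is a leaf and the foliation is not taut, then there is a compact submanifold whose frontier is a nonempty union of torus leaves, all co-oriented inward.
\end{enumerate}
\end{thm}

\begin{lem}\label{finite}
The closure of a leaf of finite depth is a finite union of leaves.
\end{lem}
\begin{proof}
A leaf $L$ of finite depth is proper, so $\overline L\setminus L$ is closed. It is the frontier of the component $U$ of its complement that contains $L$. By Dippolito \cite{Dip}, $U$ has only finitely many border leaves, and their union is dense in the frontier of $U$. These leaves have smaller depth than $L$, and the lemma follows by induction.
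\end{proof}

\subsection{Holonomy.}
Fix closed sets $\bdy I=E_0\subset E_1\subset\cdots\subset E_k\subset I$ such that $E_j$ meets each component of $I\setminus E_{j-1}$ in a bi-infinite increasing sequence converging to the two ends of that component. Write $I_k$ for $I$ with these subsets. The {\it level} of a point of $E_k$ is the least $j$ for which it lies in $E_j$.

Let $W_k$ be the group of increasing homeomorphisms of $I$ that preserve every $E_j$ and are affine on each component of $I\setminus E_k$. Then $W_0$ is trivial and
$$W_k\cong\Bigl(\prod_{n\in\Z}W_{k-1}\Bigr)\rtimes\Z .$$
We call the projection to $\Z$ the {\it shift}; on $W_0$ the shift is zero. The next lemma is a form of the commutator trick used by Gabai \cite{Gab3}.

\begin{lem}\label{wreath}
Let $B$ be a connected oriented surface whose boundary consists of $r$ circles, and let $f_1,\dots,f_r\in W_k$. Suppose that $B$ is noncompact, or that $B$ has positive genus and the shifts of the $f_i$ sum to zero. Then some homomorphism $\pi_1(B)\to W_k$ takes the boundary classes to $f_1,\dots,f_r$.
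\end{lem}
\begin{proof}
If $B$ is noncompact, the boundary classes are part of a free basis. Otherwise it suffices to write an element $(h_n)$ of shift zero as a commutator. Solve $g_ng_{n-1}^{-1}=h_n$ recursively in both directions, starting from $g_0=1$. Then $(h_n)$ is the commutator of $(g_n)$ with a generator of $\Z$.
\end{proof}

\subsection{Normal surfaces.}
Our triangulations are simplicial. We identify a normal surface with its vector of normal coordinates, and we compare vectors coordinatewise. The {\it weight} of a surface is its number of intersections with the $1$--skeleton.

Fix a maximal tree in the $1$--skeleton of each component of $\bdy N$. A co-oriented, properly embedded surface $S$ is {\it straight} if $\bdy S$ is normal, misses the trees, and crosses each edge of $\bdy N$ in only one direction.

We need the theorem of Jaco and Oertel \cite{JO} in its version for a boundary pattern $\Gamma$ \cite[Theorem 4.1.36]{Mat}. Suppose $(N,\Gamma)$ is irreducible and boundary irreducible. Let $F$ be a connected, incompressible, boundary incompressible normal surface, not a sphere, having least weight under isotopies that preserve $\Gamma$. Then no normal summand of $F$ is a sphere or a projective plane.

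\begin{lem}\label{normal}
Let $N$ be irreducible, and let $S$ be a straight incompressible surface with no sphere components. Then $S$ is isotopic, relative to its boundary, to a normal surface with the following property. If $z$ is a closed normal surface and $z\le F$ for some component $F$ of $S$, then $\chi(z)\le0$.
\end{lem}
\begin{proof}
We may give all components of $S$ least weight simultaneously, relative to their boundaries. This is the usual exchange argument: a least weight representative of one component is pushed off those already placed, across product regions, at no cost in weight (\cite[Proposition 5.4]{Wal}; compare \cite{JR}).

Now normalize $S$. A normalizing move along an edge of $\bdy N$ would need two consecutive intersections of opposite sign, so there are no such moves and $\bdy S$ stays fixed.

Let $\Gamma$ be the $1$--skeleton of $\bdy N$. Its complement in $\bdy N$ consists of open triangles, so $(N,\Gamma)$ is boundary irreducible. In each triangle the arcs of a component $F$ are linearly ordered and coherently co-oriented. Hence a boundary compressing disk missing $\Gamma$ meets $\bdy N$ in an arc with both ends on one normal arc of $\bdy F$. Since $F$ is incompressible, the boundary compression is trivial. The theorem just quoted therefore applies to $F$, and every component of $z$ is a summand of $F$.
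\end{proof}

\section{Shortening solutions}

The components of a normal surface are the orbits of a system of interval isometries \cite{AHT}, and such systems can be written as word equations \cite{SSS}. A solution of a word equation shows that certain points lie in different orbits. We must also know that certain points lie in the same orbit, and for this reason we argue directly. The two cases of the argument are modeled on the nonperiodic and periodic cases in Makanin's algorithm \cite{Mak} and in the theory of Rips \cite{GLP}.

A {\it system} $\Sigma$ consists of finitely many variables, some of which are {\it marked}, and finitely many equations $U=V$. Here $U$ and $V$ are nonempty words in the variables and their formal reverses. A {\it solution} $x$ assigns a positive integer length to each variable, so that marked variables have length $1$ and the two sides of each equation have equal length. We write $|x|$ for the sum of the lengths of the variables.

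Given a solution, think of each variable as an interval divided into unit {\it cells}. Each equation gives a further interval, its {\it row}, which is tiled in two ways by copies of the variables. A point where two tiles of the same tiling meet is a {\it junction}. The inclusions of variables as tiles generate an equivalence relation on oriented cells. When orientations are forgotten, the classes are called {\it orbits}. The solution is {\it tight} if every orbit contains a marked cell.

A tight solution $x'$ is a {\it shortening} of a tight solution $x$ if
\begin{enumerate}
\item[(S1)] $|x'|<|x|$, and $x'\equiv x \pmod 2$;
\item[(S2)] $x$ and $x'$ induce the same equivalence relation on oriented marked cells;
\item[(S3)] for each marked cell $c$ and each variable $X$, the orbit of $c$ has no more cells in $X$ for $x'$ than it has for $x$.
\end{enumerate}
A shortening of a shortening is again a shortening.

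\begin{thm}\label{shorten}
From a system $\Sigma$ one can compute an integer $b(\Sigma)$ such that every tight solution $x$ with $|x|>b(\Sigma)$ has a shortening.
\end{thm}

\begin{proof}
We use a compactness argument, arranged so that it yields a computable bound. For fixed $\Sigma$, the notions just defined are primitive recursive, so they make sense in any model of Peano arithmetic. We prove the following statement.

\vspace{.05in}
$(*)$ {\it In any model of Peano arithmetic, a tight solution $x$ of $\Sigma$ with $|x|$ nonstandard has a shortening in that model.}
\vspace{.05in}

By the compactness and completeness theorems, $(*)$ implies that for some ordinary integer $b$, Peano arithmetic proves that every tight solution with $|x|>b$ has a shortening. We find such a $b$ by listing proofs. What is proved is true, so we may take $b(\Sigma)=b$.

Fix a model and a tight solution with $n=|x|$ nonstandard. A length is {\it appreciable} if it is at least $n/q$ for some standard $q$, and {\it infinitesimal} otherwise. A {\it word} will now mean a composition, of standard length, of tile inclusions and their inverses.

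A {\it block} is an oriented subinterval of a variable or a row, with integer endpoints and with even, appreciable length. Its {\it copies} are its images under words defined on all of it. A block $J$ is {\it sparse} if any two distinct copies that lie in the same interval and have the same direction are displaced by more than $|J|/4$. A sparse block has a standard finite number of copies. If $J$ is not sparse, then composing the word for one of two close copies with the inverse of the word for the other gives a word that translates by some $p$, where $0<p\le|J|/4$. This word is defined at every point $u$ for which $u$ and $u+p$ both lie in $J$.

\vspace{.1in}\noindent{\bf Case 1.} {\it Every block contains a sparse block.}

We first show that the numbers of copies of sparse blocks have no standard bound. Otherwise let $J$ be a sparse block with the most copies. Choose a sparse block $J'\subset J$ whose images in the copies of $J$ contain no junction. By maximality these images are all the copies of $J'$. Each copy in a row lies inside a tile of each tiling, so the cells of the copies form a union of orbits. They lie only in rows and in variables of appreciable length. This contradicts tightness.

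To each sparse block $J$ we associate a new system. Cut every variable and every row at the midpoints of the copies of $J$. A piece between two consecutive cuts is a {\it segment}. The union of the segments of a variable is its {\it middle}. Cells of variables outside the middles are {\it fixed}; all marked cells are fixed.

A cut in a row at distance at least $|J|/2$ from the ends of its tile comes from a cut in the variable, and conversely. So segments of variables map onto segments of rows. For each side of each equation, call a segment of the row {\it exceptional} if it is not the image of a segment of a variable on that side. An exceptional segment is made up of fixed cells from that side. By sparseness, at most eight cuts lie at distance less than $|J|/2$ from a given junction. Hence the number of exceptional segments is bounded in terms of $\Sigma$.

Let $\Sigma_J$ have a variable for each nonempty middle and a marked variable for each exceptional segment of each side. Its equations are obtained by reading the segments of each row in the two ways. Counting segments gives a solution $x_J$ of $\Sigma_J$ in standard integers, whose cells are the segments. It is tight, since an orbit of segments with no exceptional member would give an orbit of $x$ with no marked cell.

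There are finitely many possibilities for $\Sigma_J$, and the numbers $|x_J|$ are unbounded. By the pigeonhole principle and Dickson's lemma, there are sparse blocks $J$ and $K$ such that $\Sigma_J=\Sigma_K$ and $x_K$ is a shortening of $x_J$. We may also arrange that the number of cells of each orbit in each variable has the same parity for $x_J$ and for $x_K$.

The segments in one orbit of $x_J$ have a common length. Assign this length to the corresponding orbit of $x_K$. In each variable of $\Sigma$, replace the middle defined by $J$ by the sequence of cells that $x_K$ gives it, each expanded to the length assigned to its orbit. Call the result $x'$. In a row, the two end pieces are unchanged, and between them both sides spell out the expanded row of $x_K$. So $x'$ is a solution of $\Sigma$.

In both $x$ and $x'$, the equivalence relation is generated by identifications of two kinds. The first are among fixed cells in the end pieces of rows, and these have not changed. The second identify whole oriented segments that are equivalent for $x_J$, or for $x_K$, respectively. Every segment is equivalent to an exceptional one, and $x_J$ and $x_K$ induce the same relation on oriented exceptional segments. Thus every cell is equivalent to a fixed cell, and the relation on oriented fixed cells is the same for $x$ and $x'$. It follows that $x'$ is tight and satisfies (S2). Conditions (S1) and (S3) follow from the comparison of the numbers of segments of each orbit in each middle.

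\vspace{.1in}\noindent{\bf Case 2.} {\it Some block $J_0$ contains no sparse block.}

Choose blocks $J_0\supset J_1\supset\cdots$, each half as long as the last, up to rounding. For each standard $i$ there is a word $w_i$ translating within $J_i$ by some $p_i$ with $0<p_i\le|J_i|/4$. We have $p_i=\varphi_i(x)$, where $\varphi_i$ is a linear form with standard integer coefficients that depends only on the word. The group generated by all the $\varphi_i$ is generated by finitely many of them, say $\varphi_0,\dots,\varphi_r$. Let $g=\gcd(p_0,\dots,p_r)$. It divides every $p_i$, so it is infinitesimal.

\vspace{.05in}\noindent{\it The periodic region.}
Divide all positions by $n$ and take standard parts. This gives real intervals and real isometries; write $\st(u)$ for the real point determined by a cell $u$. Let $\Omega$ be the open set of interior real points having a neighborhood that some word carries into the interior of $J_0$. A tile inclusion takes the part of $\Omega$ in the variable onto the part of $\Omega$ in the interior of the tile.

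The set $\Omega$ has finitely many components. To see this, call a component special if it contains the interior of $J_0$, or if its closure contains a junction or an end of an interval. There are finitely many special components. A tile inclusion or its inverse takes any other component that meets its domain isometrically onto a component. Following a word toward $J_0$, we find that every component has the same length as a special one. This proves the assertion.

For each component $C$ of $\Omega$ choose a standard, positive, even integer $y_C$, so that the $y_C$ satisfy every homogeneous rational linear relation that holds among the lengths $|C|$. This is possible because rational points are dense in a rational subspace. For a variable $X$, put
$$y(X)=\sum_{C\subset X}y_C,\qquad \xi(X)=\sum_{C\subset X}|C|.$$
Both sides of an equation have $\xi$--length equal to the measure of $\Omega$ in the row. Hence they have equal $y$--length.

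Give each real point the coordinate equal to the measure of the part of $\Omega$ to its left. In this coordinate $w_i$ translates by $\varphi_i(\xi)$. On $J_0$ this coordinate differs from the usual one by a constant. So if $p_i$ is infinitesimal, then $\varphi_i(\xi)=0$, and therefore $\varphi_i(y)=0$.

\vspace{.05in}\noindent{\it The new solution.}
For $0\le i\le r$ put $a_i=p_i/g$ and $b_i=\varphi_i(y)$. We claim that there is an integer $t\ge1$ such that $tg$ is infinitesimal and $\gcd_i(a_i-tb_i)=1$.

If $b=0$, take $t=1$. If $b\ne0$, then $a$ and $b$ are not proportional. For otherwise the primitive vector $a$ would be standard, each of $p_0,\dots,p_r$ would be infinitesimal, and $b$ would be zero. So some $m=a_ib_j-a_jb_i$ is nonzero, and $|m|$ is at most a standard multiple of $n/g$. A prime that divides all $a_i-tb_i$ divides $m$, and it does so for at most one residue class of $t$. Let $\omega$ be the number of primes dividing $m$. By inclusion and exclusion, at least $T/(\omega+1)-2^\omega$ integers in $[1,T]$ avoid all these classes. Hence there is a suitable $t\le4^\omega+1$. This is at most a standard multiple of $\sqrt{|m|}$, so $tg$ is infinitesimal.

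Set $x'=x-tgy$. It is a solution satisfying (S1), it is congruent to $x$ modulo $g$, and it has the same real intervals and isometries as $x$. Each $\varphi_i(x')$ is positive, and $\gcd(\varphi_0(x'),\dots,\varphi_r(x'))=g$. We next show that both $x$ and $x'$ have the following property.

\vspace{.05in}
$(**)$ {\it Two cells with the same direction, whose real points lie in one component of $\Omega$ and whose positions are congruent modulo $g$, are equivalent.}
\vspace{.05in}

Let $q_i$ be the translation length of $w_i$ for the solution in question. Say that a cell is inside $J_j$ if its real point is interior to $J_j$. The word $w_i$ shows that $u\sim u+q_i$ when both cells are inside $J_i$. If $j<i$, a pair $u,u+q_i$ inside $J_j$ can be moved inside $J_{j+1}$ by repeated translation by $\pm q_j$, because $q_j+q_i$ is at most $3|J_{j+1}|/4$ up to an infinitesimal. By downward induction on $j$, we have $u\sim u+q_i$ throughout the inside of $J_0$. The theorem of Fine and Wilf \cite{FW} says that a sequence of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$. It gives $u\sim u+g$ inside $J_0$. Any cells $u$ and $u+g$ with $\st(u)\in\Omega$ are carried inside $J_0$ by a word, so they too are equivalent. Induction in the model now gives $(**)$.

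\vspace{.05in}\noindent{\it Comparison of orbits.}
The variables and rows of $x$ are obtained from those of $x'$ by inserting $tgy_C$ cells at the middle of each component $C$. Let $\sigma$ be the resulting injection from cells of $x'$ to cells of $x$. Let $\tau$ be a left inverse that sends each inserted cell to a cell in congruent position modulo $g$, within distance $g$ of the point of insertion. Both maps are definable in the model. They preserve real points, positions modulo $g$, directions and marked cells.

Let $u$ be a cell of a variable of $x'$, and let $v$ be its image under a tile inclusion. We compare $\sigma(v)$ with the image of $\sigma(u)$ under the same inclusion for $x$. If $\st(v)\in\Omega$, the two cells are equivalent by $(**)$. If $\st(v)\notin\Omega$, then also $\st(u)\notin\Omega$. The measure of $\Omega$ to the left of $\st(v)$ is the sum of its measures in the earlier tiles and on the appropriate side of $\st(u)$. This is a linear relation among the $|C|$, so it holds among the $y_C$, and the two cells are equal.

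In either case $\sigma(u)\sim\sigma(v)$. By induction in the model, $\sigma$ preserves equivalence of oriented cells. The same argument applies to $\tau$, and $(**)$ gives $\sigma\tau(u)\sim u$. So $\sigma$ induces a bijection on equivalence classes. Therefore $x'$ is tight and satisfies (S2). Since $\sigma$ is injective on each variable, (S3) holds as well.
\end{proof}

\section{Towers}

\subsection{Towers and windows.}
A {\it labeled manifold} is a $3$--manifold $N$, no component of which is a solid torus, with a partition $\bdy N=R_+\sqcup R_-\sqcup T$ into unions of components, where $T$ consists of tori. We write $R=R_+\cup R_-$. We consider foliations of $N$ that are tangent to $R$, point outward along $R_+$ and inward along $R_-$, and meet $T$ transversely in suspensions.

A {\it $k$--tower} on $N$ is such a foliation together with closed saturated sets $R=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_k$ satisfying the following conditions, where $1\le j\le k$.
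\begin{enumerate}
\item[(T1)] $\Lambda_j\setminus\Lambda_{j-1}$ is a properly embedded surface in $N\setminus\Lambda_{j-1}$.
\item[(T2)] A transverse arc that meets $\Lambda_{j-1}$ only in one endpoint meets $\Lambda_j$ infinitely often, unless that endpoint lies on a torus component of $R$.
\item[(T3)] Each component of $N\setminus\Lambda_k$, completed by its border leaves, is a product $F\times I$ with the product foliation.
\item[(T4)] No leaf is a sphere, and no leaf in $\Lambda_k\setminus R$ is a torus.
\end{enumerate}
Thus $N$ has a $0$--tower exactly when $(N,R_-,R_+)\cong(F\times I,F\times0,F\times1)$ for a closed surface $F$ with no sphere components.

A torus leaf of a tower lies in $R$ or in a component $T^2\times I$ of $N$ with the product foliation. So there is no Reeb component, and Theorem \ref{classical}(1) applies.

Fix the $I$--coordinate on each product in (T3). A transverse arc joining non-torus components of $R_-$ and $R_+$ is then a copy of $I_k$. A transverse annulus fibered by such arcs has holonomy in $W_k$. For $k\ge1$, the shift of this holonomy is the intersection number of the core of the annulus with $\Lambda_1\setminus R$.

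A {\it window} is an $I$--bundle $P\subset N$ over a compact surface, which meets $\bdy N$ exactly in the associated $\bdy I$--bundle, and only in $R$. It is {\it large} if each component of its base contains two disjoint one-holed tori.

\begin{lem}\label{coherent}
If $N$ has a tower, then every large window is a product $B\times I$ with $B\times0\subset R_-$ and $B\times1\subset R_+$.
\end{lem}
\begin{proof}
Otherwise there is a one-holed torus $Q$ in the base for which both ends of $Q\times I$ lie in $R_+$, say. Because of the second one-holed torus, the curves $\bdy Q\times\bdy I$ are essential in $R_+$, and hence in $N$. In $R_+$ replace $Q\times\bdy I$ by $\bdy Q\times I$. This preserves the homology class, raises the Euler characteristic by two, and creates no sphere. It contradicts Theorem \ref{classical}(1).
\end{proof}

\subsection{Cutting and spinning.}
A compact, co-oriented, properly embedded surface $S\subset N$ is a {\it cutting surface} if each component of $\bdy S$ meets a loop in $\bdy N$ that crosses $\bdy S$ only positively. We allow $S$ to be empty. A straight surface is a cutting surface: use the loop formed by an edge and a path in the tree. We call $S$ {\it recurrent} if it is nonempty and each of its components meets a loop in $N$ that crosses $S$ only positively.

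Let $N|S$ be the sutured manifold obtained by decomposing along $S$ \cite{Gab}. The copy of $S$ that points out of $N|S$ is added to $R_+$, and the other copy to $R_-$. There is one annular suture for each component of $\bdy S$. These are the annuli into which $\bdy S$ cuts $T$, and neighborhoods of the corners at which the new $R_+$ meets the new $R_-$.

If there are annular sutures, let $C$ be a connected surface of genus two with one boundary circle for each of them. Glue $C\times I$ to $N|S$ along these annuli, compatibly with orientations and with $R_\pm$. We call $C\times I$ the {\it cap} and denote the result by $N_S$. If $\bdy S=\emptyset$, put $N_S=N|S$. The cap is a large window in $N_S$. When $S$ is recurrent or has no torus components, no component of $N_S$ is a solid torus, so $N_S$ is again a labeled manifold.

\begin{lem}\label{cap}
Suppose $N|S$ has a foliation with sets $\Lambda_0\subset\cdots\subset\Lambda_k$ as in the definition of a $k$--tower, and the foliation is transverse to the $I$--fibers of the annular sutures. Then $N_S$ has a $k$--tower.
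\end{lem}
\begin{proof}
The holonomies around the sutures lie in $W_k$. The cores of the sutures bound a pushed-in copy of $R_+$, so the shifts sum to zero. Lemma \ref{wreath} extends the foliation and the sets $\Lambda_j$ over the cap. Conditions (T1) and (T2) are clear. Condition (T3) holds because an element of $W_k$ that preserves a component of $I\setminus E_k$ is the identity on it. A leaf meeting the cap contains a covering space of $C$, which gives (T4).
\end{proof}

We recall how a cutting surface is spun. Let $R'$ be $R$ with those tori that miss $S$ removed. Attach a collar $R'\times[0,\infty]$ to $N$. Choose $\theta\colon R'\to\R/\Z$ with regular level set $\theta^{-1}(0)=\bdy S\cap R'$, and set
$$L=S\cup\{(p,t): t<\infty,\ t+\theta(p)=0\}.$$
The sign of $\theta$ is chosen so that $L$ is co-oriented like $R'$ in the collar.

The surface $L$ cuts each collar ray into an initial interval and infinitely many full intervals. Adding the initial intervals to $N|S$ does not change its homeomorphism type, and we regard them as part of $N|S$. The full intervals form a product $A\times I$, where $A$ is the part of $L$ in the collar. Thus cutting along $L$, and deleting $R'\times\infty$, gives
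\begin{equation}\label{spun}
(N|S)\cup(A\times I),
\end{equation}
glued along the sutures that come from $\bdy S\cap R$.

Every component of $A$ that has boundary is noncompact. Indeed, a loop crossing $\bdy S$ only positively, traversed repeatedly in the appropriate direction, lifts to a path in $A$ on which $t\to\infty$. The other components of $A$ are copies of the components of $R'$ that miss $S$.

\begin{prop}\label{cut}
Let $N$ be triangulated and have a $k$--tower, $k\ge1$. Then there is a straight incompressible surface $S$, with no sphere or torus components, such that $N_S$ has a $(k-1)$--tower.
\end{prop}
\begin{proof}
Put $L=\Lambda_1\setminus R$, and fiber a collar of $R$ by transverse arcs. By (T2), $L$ accumulates on every non-torus component of $R$.

Suppose $L$ accumulates on a component $R_0$. Then it meets each collar fiber in a sequence converging to $R_0$, and holonomy acts on the tail of this sequence by shifts. These shifts define a class in $H^1(R_0;\Z)$. For any $\theta\colon R_0\to\R/\Z$ in the corresponding homotopy class, we can reparametrize the fibers of a smaller collar so that $L$ is given there by $t+\theta(p)=0$. If $R_0$ is a torus, the class is nonzero by (T4).

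Choose $\theta$ equal to $1/2$ on the maximal tree and affine on each simplex. Remove these smaller collars, identify what remains with $N$, and let $S$ be the part of $L$ that remains. On each torus of $T$, the curves of $\bdy S$ are essential and coherently co-oriented, so after an isotopy they too form the level set of such a map $\theta$. Hence $S$ is straight, and $L$ is obtained by spinning $S$.

No component of $A$ is a disk, so $S$ is $\pi_1$--injective in $L$ and therefore in $N$. By (T4) it has no sphere or torus components. In \eqref{spun}, the sets $\Lambda_1\subset\cdots\subset\Lambda_k$ restrict to $N|S$ and satisfy the hypothesis of Lemma \ref{cap}, with $k-1$ in place of $k$.
\end{proof}

The second part of the next proposition is in the spirit of Brittenham's theorem on laminations in $I$--bundles \cite{Bri}.

\begin{prop}\label{spin}
Let $N$ be a labeled manifold.
\begin{enumerate}
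\item Let $k\ge1$, and let $S$ be a cutting surface with no torus components. If $N_S$ has a $(k-1)$--tower, then $N$ has a $k$--tower.
\item Let $k\ge0$. If $N$ has a $k$--tower and $P$ is a large window, then $N$ has a $k$--tower transverse to the fibers of $P$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove the two statements together by induction on $k$, beginning with some reductions for (2). By Lemma \ref{coherent}, $P=B\times I$. If an annulus of $\bdy B\times I$ is compressible, its ends bound disks in $R$, and these disks miss the interior of $P$. By irreducibility the annulus cuts off a ball $D^2\times I$, which we add to $P$. A closed component of $B$ gives a product component of $N$, where there is nothing to prove. So we assume that the annuli $\bdy B\times I$ are $\pi_1$--injective and that no component of $B$ is closed.

For $k=0$, the manifold $N$ is a product and the annuli are isotopic to vertical ones \cite{Wal}. The fibration of $P$ then extends to a product structure on $N$. This proves (2) for $k=0$. Now let $k\ge1$ and assume (2) for $k-1$.

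\vspace{.05in}\noindent{\it Proof of (1).}
Choose a $(k-1)$--tower on $N_S$ transverse to the fibers of the cap, and restrict it to $N|S$. The holonomies around the sutures lie in $W_{k-1}$. By the noncompact case of Lemma \ref{wreath}, the foliation and its saturated sets extend over $A\times I$ in \eqref{spun}, transversely to the fibers. Over closed components of $A$ use trivial holonomy.

Reglue along $L$ and add the leaves $R'\times\infty$. This gives a foliation of $N$ with its collar, which is again a copy of $N$. Take $\Lambda_1=R\cup L$, and raise the indices of the other saturated sets by one. Conditions (T1)--(T3) hold by construction. A closed leaf in the new $\Lambda_k\setminus R$ is a component of $S$, a copy of a non-torus component of $R$, or an interior leaf in the old $\Lambda_{k-1}$. So (T4) holds.

\vspace{.05in}\noindent{\it Proof of (2).}
Put $L=\Lambda_1\setminus R$. By uniqueness of collars, we may assume that the fibers of $P$ agree near $R$ with transverse collar fibers. By (T2), $L$ accumulates on both ends of $P$, and near them it has the spun form above. We shall make $L$ transverse to the fibers of $P$ by isotopies with compact support in $N\setminus R$. These carry the tower along.

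Make $L$ transverse to $\bdy B\times I$ and remove inessential circles of intersection. Consider one of the annuli. If its core has nonzero intersection number with $L$, then $L$ meets it near each end in coherently oriented spirals. The intersection therefore consists of lines running from one end to the other, and we can make them positively transverse to the fibers. If the intersection number is zero, the intersection consists of essential circles. We make these transverse to the fibers; all but finitely many of them are positive.

Arrange that the number of negative circles is as small as possible. Then no component of $L\cap P$ is an annulus parallel into $\bdy B\times I$. For such an annulus has a negative boundary circle, and an innermost one can be pushed out of $P$.

The surface $L\cap P$ is incompressible in $P$. Take vertical rectangles over arcs that cut $B$ into disks, and remove their circles of intersection with $L$. Suppose an arc of intersection has both ends on one vertical side of a rectangle. An outermost such arc gives a boundary compression of $L\cap P$ along an arc that joins two adjacent circles of opposite sign. The component containing these circles is then a boundary parallel annulus, which has been excluded.

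So every arc crosses its rectangle. Over each complementary disk, $L$ now meets the vertical boundary in horizontal circles, and these bound disks of $L$. Hence we can make $L$ transverse to all fibers of $P$. Each component of $L\cap P$ covers a component of $B$, and is either positive or negative.

Apply the proof of Proposition \ref{cut}, using very thin collars and taking $\bdy S$ transverse to $\bdy B\times\bdy I$. We obtain $S$ such that $N_S$ has a $(k-1)$--tower. A negative component of $L\cap P$ stays away from $R$. It is therefore compact, and so it is a section over a component of $B$. All sheets over that component are then sections, and two adjacent ones have opposite signs. For thin enough collars, the region between them is a large window of $N_S$ with both ends in $R_+$ or both in $R_-$. This contradicts Lemma \ref{coherent}. Thus $L$ is positively transverse to the fibers of $P$.

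It follows that $P\cap(N|S)$ is fibered by arcs between consecutive points of $L$. Its vertical boundary lies in $\bdy B\times I$ and in the sutures. Its union with the cap is a window $P_1$ of $N_S$. A component of $P_1$ either contains the cap or has as its base a finite cover of a component of $B$. So $P_1$ is large. By induction, $N_S$ has a $(k-1)$--tower transverse to the fibers of $P_1$. Use this tower in the construction of (1). The resulting $k$--tower is transverse to the fibers of $P$, both in $N|S$ and in $A\times I$.
\end{proof}

\begin{cor}\label{replace}
Let $N$ have a $k$--tower, and let $B\times I$ be a large window. Let $B'$ be a compact oriented surface with $\bdy B'=\bdy B$, every component of which has genus at least two. Suppose that boundary circles lying in one component of $B$ lie in one component of $B'$. Then the manifold obtained by replacing $B\times I$ by $B'\times I$ has a $k$--tower.
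\end{cor}
\begin{proof}
Take a tower transverse to the fibers of $B\times I$. The shifts around the boundary of each component of $B$ sum to zero, so the same is true for $B'$. Extend over $B'\times I$ as in Lemma \ref{cap}.
\end{proof}

\subsection{Towers and depth.}
Let $M$ be connected and irreducible, with empty or toral boundary, and not a solid torus. Label it by $T=\bdy M$.

\begin{thm}\label{depth}
We have $\depth(M)\le k$ if and only if there is a recurrent cutting surface $H$ such that $M_H$ has a $k$--tower. If there is such an $H$, it can be chosen incompressible, without sphere components, and straight in any given triangulation.
\end{thm}

\begin{proof}
Suppose $M$ has a taut foliation of depth at most $k$. Choose a transverse one-dimensional foliation that restricts to a circle fibration of $\bdy M$. Cover $M$ by the interiors of finitely many boxes that are products for both foliations. Let $\Lambda$ be the closure of the union of the leaves through their tops and bottoms. By Lemma \ref{finite}, $\Lambda$ is a finite union of leaves. Each complementary region is a product fibered by transverse arcs, and we refoliate it with the product foliation.

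Let $H$ be the union of the compact leaves of $\Lambda$. It is nonempty, and it is recurrent because the original foliation is taut. It is incompressible and has no sphere components. Its boundary curves are essential and coherently co-oriented on each torus, so it can be made straight. In $M|H$ the unions of the leaves of $\Lambda$ of depth at most $j$ satisfy (T1), (T3) and (T4). We thicken the leaves to obtain (T2).

Let $L$ be a leaf of $\Lambda$ in $M|H$, of depth $i$. For each side of $L$, let $m$ be the least depth of a leaf of $\Lambda$ accumulating on that side, with $m=k+1$ if there is none. Then $m>i$. Replace $L$ by $L\times J$, with the product foliation, where $J\subset I_k$ is a closed interval or a point. We choose $J$ to contain a point of level $i$ and none of lower level, and so that its end on each side of $L$ has level $m-1$. For a boundary leaf, the end of $J$ on $\bdy(M|H)$ is its only point of level $0$. Torus boundary leaves are left unthickened, at level $0$.

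Let $\Lambda_j$ be the union of the sets $L\times(J\cap E_j)$. A thickened leaf of depth $i$ accumulates only on leaves of level at most $i-1$. So the $\Lambda_j$ are closed and (T1) holds. Condition (T2) holds inside $L\times J$ by the definition of $I_k$. It holds outside an end of level $m-1$ because $\Lambda_m$ accumulates there when $m\le k$. Conditions (T3) and (T4) persist. Lemma \ref{cap} now gives a $k$--tower on $M_H$.

Conversely, take a $k$--tower on $M_H$ transverse to the fibers of the cap. Restrict it to $M|H$ and reglue along $H$. This gives a foliation of $M$ that is a suspension on each boundary torus. By (T1), leaves in $\Lambda_j$ have depth at most $j$. On a transversal, any two points of a leaf outside $\Lambda_k$ are separated by $\Lambda_k$. So such a leaf accumulates only on $\Lambda_{k-1}$, and it is compact if $k=0$. The depth is therefore at most $k$.

Suppose the foliation is not taut, and take a submanifold as in Theorem \ref{classical}(2). Its frontier tori lie in $H$ or in product components $T^2\times I$ of $M|H$. Enlarge it across these products. We obtain a submanifold whose frontier is a nonempty union of components of $H$, all co-oriented inward. This contradicts the recurrence of $H$.
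\end{proof}

\section{Finding the cutting surfaces}

\begin{thm}\label{list}
From a triangulated labeled manifold $N$ one can construct a finite set $\mathcal S(N)$ of straight normal surfaces with the following property.

Suppose $N$ is irreducible. Let $S$ be a straight incompressible surface without sphere components, which is recurrent or has no torus components. If $N_S$ has a $k$--tower, then so does $N_{S'}$ for some $S'\in\mathcal S(N)$. Moreover, $S'$ is recurrent if $S$ is, and $S'$ has no torus components if $S$ has none.
\end{thm}

\begin{proof}
In this proof, {\it bounded} means bounded by a number that can be computed from the triangulation. We find $S'$ with a bounded number of normal disks. The set $\mathcal S(N)$ then consists of all straight normal surfaces within that bound. By Lemma \ref{normal}, we may assume that $S$ is normal and has the property stated there.

\vspace{.1in}\noindent{\bf Step 1.} {\it Guts and bundles.}
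A {\it gap} is a piece of an edge between consecutive points of $S$, a piece of a face between consecutive parallel normal arcs, or a piece of a tetrahedron between consecutive parallel normal disks. Gaps of the last kind are {\it slabs}.

Suppose two distinct disk types in a tetrahedron are consecutive along some edge. Between them lies either one edge gap, or two edge gaps joined by a face gap. We call this a {\it separator}. In each tetrahedron containing it, an edge gap or a face gap belongs to exactly one slab or separator.

A regular neighborhood in $N|S$ of the union of all gaps is an $I$--bundle, the parallelity bundle of \cite{Lac}. We call its components {\it bundles}. The closure of its complement is the {\it guts} $G$. This is the exterior of the branched surface obtained by identifying parallel normal disks \cite{FO}. The frontier of $G$ is made of rectangles indexed by the separators. The manifold $G$, with these rectangles and with the pieces of $R_\pm$ and $T$ in its boundary, depends only on which disk types occur and on the co-orientations of the first and last disk of each type.

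Call a bundle {\it coherent} if it is a product with one end in $R_-$ and the other in $R_+$. Since $S$ is straight, every bundle that meets $\bdy N$ is coherent. We widen the sutures of $N|S$ so that they contain the intersections of these bundles with $\bdy N$. The union of the cap and these bundles is then a connected large window of $N_S$, which we call the {\it outer window}. Its frontier consists of the frontiers of these bundles and the parts of the sutures that lie in $G$.

\vspace{.1in}\noindent{\bf Step 2.} {\it Removing parallel components.}
Suppose a component $F$ of $S$ does not touch $G$. On each side of $F$ is a bundle that is a whole component of $N|S$. The two bundles are distinct, since every component of $N$ contains a vertex.

Both bundles are coherent. This has been noted if $F$ has boundary. If $F$ is a torus, it follows from recurrence. If $F$ is closed and has higher genus, a bundle that is not coherent would be a component of $N_S$ whose boundary lies in $R_+$ alone or in $R_-$ alone. That boundary is null-homologous, contrary to Theorem \ref{classical}(1).

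Deleting $F$ therefore removes one product component from $N|S$. In $N_S$ this either removes a component or replaces a large window as in Corollary \ref{replace}. All our hypotheses persist. So we may assume that every component of $S$ touches $G$. Each component then contains the first or last disk of some type. Hence the number of components of $S$ is bounded, and so is the number of bundles.

\vspace{.1in}\noindent{\bf Step 3.} {\it Euler characteristics of bundles.}
Let $W$ be a bundle that misses $\bdy N$, and let $w$ be the vector counting its slabs of each disk type. Count the face gaps of $W$ from the two sides of each face. This shows that $w$ satisfies the matching equations with an inhomogeneous term whose entries are $0$ or $\pm1$. This term depends only on which separators belong to $W$.

The Euler characteristic of the base of $W$ is the number of its edge gaps, minus the number of its face gaps, plus the number of its slabs. Thus it equals $\chi(w)+c$. Here $\chi$ is the usual linear function of normal coordinates, and $c$ depends only on the separators in $W$.

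One end of $W$ lies on one side of a component $F$ of $S$, so $w\le F$. By Lemma \ref{normal},
\begin{equation}\label{nonpos}
\chi(z)\le0\quad\text{for every closed normal surface } z\le w.
\end{equation}

Write $w=w_0+z_1+\cdots+z_m$, where $w_0$ is a minimal nonnegative integer solution of the inhomogeneous equations and the $z_i$ are closed fundamental surfaces. All these vectors are bounded. Let $u$ be the sum of $w_0$ and all the $z_i$ with $\chi(z_i)<0$, unless there are more than $\kappa$ of these, in which case we use only $\kappa$ of them.

The number of boundary circles of the base of a bundle is bounded. We can therefore compute a value of $\kappa$ for which, in the second case, every connected surface with this many boundary circles and with Euler characteristic at most $\chi(u)+c$ contains two disjoint one-holed tori. With this choice $u$ is bounded, and $u\le w$.

\vspace{.1in}\noindent{\bf Step 4.} {\it The system.}
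For each disk type that occurs, list its disks and slabs in their alternating order, and regard them as cells. Add one cell for each separator. An orientation of a cell is a transverse direction. Mark the following cells:
\begin{itemize}
\item[-] all separators, and the first and last disk of each type;
\item[-] one cell in each component of $S$ and in each bundle, chosen to meet $\bdy N$ if the component or bundle does;
\item[-] for each bundle $W$ missing $\bdy N$, a set of its slabs with vector $u$;
\item[-] the two disks next to each marked slab.
\end{itemize}
The marked cells are the marked variables, and the maximal runs of unmarked cells in the lists are the other variables. For each edge that meets $S$ and each pair of tetrahedra containing it, reading the cells along the edge in the two tetrahedra gives an equation.

We obtain a system $\Sigma$ and a solution $x$ whose orbits are the components of $S$ and the bundles. The solution is tight. The number of marks is bounded, so $\Sigma$ belongs to a finite list that can be constructed from the triangulation. By Theorem \ref{shorten}, either $|x|$ is bounded and we are done, or $x$ has a shortening $x'$ with $|x'|$ bounded.

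By the parity condition in (S1), the lists for $x'$ still alternate between disks and slabs, and marked cells keep their kinds. So $x'$ gives a collection of normal disks of the same types as $S$. The numbers of points on each edge agree, and these determine the numbers of arcs in each face. Hence the disks form a normal surface $S'$. Its components and its bundles are the orbits of $x'$.

\vspace{.1in}\noindent{\bf Step 5.} {\it Comparing $S$ and $S'$.}
By tightness and (S2), the components and bundles of $S'$ correspond bijectively to those of $S$. Also $S'$ has a unique co-orientation that agrees with that of $S$ on the marked disks. So $S'$ has the same guts $G$.

Let $W$ and $W'$ be corresponding bundles. By (S2) they contain the same separators, with the same relative orientations, and one is twisted exactly when the other is. Each has a marked cell whose neighboring disks are marked. So their ends lie on corresponding sides of corresponding components, and one is coherent exactly when the other is.

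By the choice of marks and by (S3), a component or bundle of $S'$ meets $\bdy N$ exactly when the corresponding one of $S$ does. In particular, all gaps of $S'$ on edges of $\bdy N$ lie in coherent bundles. Thus $S'$ is straight, and the two outer windows have the same frontier in $G$.

Suppose $W$ misses $\bdy N$, and let $w'$ count the slabs of $W'$. The marks and (S3) give $u\le w'\le w$. These three vectors satisfy the same inhomogeneous equations. So $w-w'$ and $w'-u$ are closed normal surfaces, and \eqref{nonpos} gives
$$\chi(w)\le\chi(w')\le\chi(u).$$

If $u$ contains every $z_i$ of negative Euler characteristic, then \eqref{nonpos} gives $\chi(u)=\chi(w)$. The bases of $W$ and $W'$ are then connected surfaces with the same Euler characteristic, boundary and orientability. The identification of the frontiers of $W$ and $W'$ respects the orientation of $N$, and in the untwisted case it respects the two ends. It therefore extends to a homeomorphism $W\to W'$ preserving $R_\pm$.

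Otherwise $W$ and $W'$ are both large, by the choice of $\kappa$. Then $W$ is coherent by Lemma \ref{coherent}, and hence so is $W'$.

It follows that $N_{S'}$ is obtained from $N_S$ by replacing some connected large windows, including the outer window, by connected large product windows with the same frontiers. By Corollary \ref{replace}, $N_{S'}$ has a $k$--tower.

Finally, one side of a closed component of $S$ or $S'$ is a union of pieces of $\bdy G$ and ends of bundles. So corresponding closed components are homeomorphic, unless both have genus at least two. Thus no new torus component appears. The directed graphs dual to $S$ and $S'$ are isomorphic, so $S'$ is recurrent if $S$ is.
\end{proof}

\section{Finding the depth}

\begin{prop}\label{decide}
There is an algorithm that decides, for a triangulated labeled manifold $N$ and an integer $k\ge0$, whether $N$ has a $k$--tower.
\end{prop}
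\begin{proof}
We use induction on $k$. For $k=0$ we must decide whether $N$ is a product from $R_-$ to $R_+$ over a closed surface with no sphere components. This is classical \cite{JT,Mat}.

Let $k\ge1$. For each $S\in\mathcal S(N)$ with no torus components, triangulate $N_S$ and decide whether it has a $(k-1)$--tower. If one of these does, then $N$ has a $k$--tower by Proposition \ref{spin}(1). Conversely, if $N$ has a $k$--tower, then $N$ is irreducible. Proposition \ref{cut} and Theorem \ref{list} then show that one of these surfaces succeeds.
\end{proof}

\begin{thm}\label{main}
There is an algorithm that computes $\depth(M)$ for any triangulated compact, connected, orientable, irreducible $3$--manifold $M$ whose boundary is empty or a union of tori. When the depth is finite, the algorithm also returns a sequence of surfaces from which a taut foliation of that depth is built.
\end{thm}
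\begin{proof}
First decide whether $M$ is a solid torus \cite{JT}. If it is, its depth is zero. Otherwise, by Theorems \ref{depth} and \ref{list}, we have $\depth(M)\le k$ exactly when $M_H$ has a $k$--tower for some recurrent $H\in\mathcal S(M)$. Recurrence can be read from the dual graph, so Proposition \ref{decide} decides this condition.

A recurrent surface has nonseparating components. So if $H^1(M;\Z)=0$, the depth is infinite. If $H^1(M;\Z)\ne0$, the depth is finite by \cite[Theorem 5.5]{Gab}, and we test $k=0,1,2,\dots$ until the answer is yes.

The successful branch of the search gives $H$ and $k$ further cutting surfaces, ending with a product. The constructions in Proposition \ref{spin}(1) and Theorem \ref{depth} turn these into a taut foliation of depth $k$.
\end{proof}

\begin{cor}
The depth of a knot in $S^3$ can be computed from a diagram. For every $n$ one can recognize the hyperbolic knots of depth $n$, and those of depth at least $n$.
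\end{cor}
\begin{proof}
A knot exterior is irreducible and can be triangulated from a diagram. By Thurston's hyperbolization theorem, the knot is hyperbolic exactly when its exterior has no essential disk, annulus or torus, and this is decidable \cite{JT,Mat}.
\end{proof}

\begin{rem}
We end with what has not been proved. Calegari's question also asks for a procedure that produces a hyperbolic knot of depth $n$. Listing diagrams and applying the corollary finds such a knot whenever one exists, but we do not prove existence here. Some authors require in addition that the boundary of a knot exterior be foliated by circles. We allow any suspension, and our algorithm does not address that variant. Finally, the bound in Theorem \ref{shorten} is found by a search, so we obtain no estimate for the running time.
\end{rem}

\end{document}
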